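\documentclass[11pt,a4paper]{amsart}
\usepackage{a4wide,amsmath,amssymb,hyperref}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\IB}{I_{\mathrm{B}}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Var}{Var}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}

\title[Thermodynamic limit of the Euler--Zeitlin system]{The thermodynamic limit of the Euler--Zeitlin system and its departure from Miller--Robert--Sommeria theory}
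\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The equilibrium statistical mechanics of Zeitlin's matrix model for the Euler equations on the sphere is determined in the limit of infinite resolution, with energy, angular momentum and all Casimirs prescribed. We prove that the microcanonical measure concentrates on the maximizers of an entropy given by a spherical integral. The maximizers are steady or rigidly rotating Euler flows, and we derive their mean-field equation. We then prove that they are not the equilibria of Miller--Robert--Sommeria theory: for vortex patch data and for generic smooth data, at every energy, the two theories share no equilibrium, except possibly zonal flows that are monotone in latitude. The new equilibria also describe the long-time limit of a stochastic Lie--Poisson system with transport noise and damping.
\end{abstract}

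\maketitle

{\small\textbf{Mathematics Subject Classification } 76F55, 60F10, 60B20, 65P10, 60H10}

\section{Introduction}
A principal reason for using structure-preserving discretizations of ideal fluids is the expectation that they produce the right long-time statistics. For the two-dimensional Euler equations, the standard such discretization is Zeitlin's model \cite{Ze91,Ze04}. It is a Lie--Poisson system on $N\times N$ matrices that conserves analogues of the energy and of the Casimirs, and it converges on finite time intervals \cite{Ga,MV26}. Deterministic \cite{MV20,BM} and stochastic \cite{EJLL} integrators preserve its coadjoint orbits and their symplectic structure. In particular, the midpoint method of Ephrati, Jansson, Lang and Luesink \cite{EJLL} makes long stochastic simulations feasible at large $N$. This raises the question of which statistics the preserved structure selects as $N\to\infty$.

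The natural candidate is the theory of Miller, Robert and Sommeria (MRS) \cite{Mi,RS}, which maximizes a Boltzmann mixing entropy under the same conservation laws. Its rigorous derivations \cite{MR,BET} start from lattice measures that are not tied to any dynamics, whereas Galerkin truncations have a Liouville theorem but lose the higher Casimirs. Zeitlin's model has both a Liouville theorem and the Casimirs. It is therefore the natural test of the question, raised by Bouchet and Corvellec \cite{BC}, whether all reasonable truncations lead to the same limit measure.

We determine the limit for Zeitlin's model and answer this question in the negative. In informal terms, the results are the following.
\begin{itemize}
\item The microcanonical measure concentrates at speed $N^2$ on the maximizers of an entropy from free probability. The maximizers are steady or rigidly rotating Euler flows and solve a nonlocal mean-field equation (Theorem~\ref{th:micro}).
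\item For vortex patch data and for generic smooth data, these flows are \emph{not} MRS equilibria, at any energy. The only possible exceptions are zonal flows that are monotone in latitude, and these are excluded when the angular momentum is small compared with the energy (Theorem~\ref{th:notMRS}).
\item With transport noise and an orbit-preserving damping, the new equilibria are reached from every initial condition (Theorem~\ref{th:langevin}).
\end{itemize}

The statistical relevance of higher Casimirs in Zeitlin's model was observed numerically by Abramov and Majda \cite{AM}. Iyer and Rajeev \cite{IR} proposed the volume of a matrix orbit as an entropy, which is a function of the Casimirs alone. Flandoli, Pappalettera and Viviani \cite{FPV} passed to the limit in the Gaussian enstrophy measure and left measures involving higher Casimirs as an open problem. Averaging over coadjoint orbits is studied in \cite{Hu}, and MRS equilibria on the sphere are computed in \cite{RI}. That lattice versions of the theory depend on the relative sizes of the cells was pointed out in \cite{IG}.

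Our main external input is the existence of the limit of the Harish-Chandra--Itzykson--Zuber (HCIZ) integral, due to Guionnet and Zeitouni \cite{GZ}. The closest earlier result is by Belinschi, Guionnet and Huang \cite{BGH}. They differentiated this limit and obtained large deviations for the empirical distribution of the diagonal entries of a random matrix with given spectrum. Up to normalization, our rate function is theirs, evaluated at the distribution of the vorticity. Section~\ref{sec:ldp} follows their strategy of tilting by spherical integrals, with a direct proof of the differentiability that is needed. The comparison with MRS theory rests on an inversion relation of the type found by Matytsin \cite{Ma}, which we prove in the required form.

Section~\ref{sec:geometry} introduces the model and MRS theory. The large deviation principle is proved in Section~\ref{sec:ldp} and the equilibrium equations are derived in Section~\ref{sec:equilibria}. The two theories are compared in Section~\ref{sec:comparison}. Section~\ref{sec:stoch} treats stochastic dynamics, Section~\ref{sec:examples} contains examples, and Section~\ref{sec:conclusion} lists what remains open.

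\section{Geometric structure of the Euler--Zeitlin system}\label{sec:geometry}
Let $\dd x$ be the area measure on $S^2\subset\R^3$, normalized to mass one. We write $\langle\cdot,\cdot\rangle$ for the $L^2$ pairing and $L^2_0$ for the functions of mean zero. The \emph{law} of a function is the image of $\dd x$ under it. A vorticity $\omega\in L^2_0$ has stream function $\psi=(-\Delta)^{-1}\omega\in L^2_0$. The Euler equations $\partial_t\omega+\operatorname{div}(\omega\nabla^\perp\psi)=0$ conserve the law of $\omega$, which encodes the Casimirs $\int f(\omega)\,\dd x$. They also conserve the energy and angular momentum
\[
\Phi(\omega)=(H(\omega),L(\omega))=\Bigl(\tfrac12\langle\psi,\omega\rangle,\ \int x\,\omega\,\dd x\Bigr)\in\R^4 .
\]
For $(\beta,\gamma)\in\R\times\R^3$, the gradient of $\beta H+\gamma\cdot L$ at $\omega$ is the \emph{relative stream function}
\[
\varphi=\beta\psi+\gamma\cdot x .
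\]
A bounded $\omega$ is a \emph{relative equilibrium} if $\operatorname{div}(\omega\nabla^\perp\varphi)=0$ for some $(\beta,\gamma)\neq0$. The corresponding Euler solution is steady or rotates rigidly. This is the case if $\omega=F(\varphi)$ with $F$ bounded, since $F(\varphi)\nabla^\perp\varphi$ is a skew gradient. We call $\omega$ \emph{monotone zonal} if it is a monotone function of $n\cdot x$ for some $n\ne0$. This includes the \emph{linear} functions $\gamma\cdot x$.

\subsection{The matrix model}
We identify $\mathfrak{su}(N)^*$ with the traceless Hermitian matrices, set $\tau=\frac1N\Tr$, and write $\|\cdot\|$ for the operator norm. Let $Y_{\ell m}$ be the real orthonormal spherical harmonics and let $\cP$ be the span of those with $\ell\geq1$. For $1\le\ell<N$, let $T_{\ell m}$ be the Berezin--Toeplitz matrix of $Y_{\ell m}$, normalized by $\tau(T_{\ell m}^2)=1$. These matrices form an orthonormal basis. Define $T_NY_{\ell m}=T_{\ell m}$ and $\Delta_NT_{\ell m}=-\ell(\ell+1)T_{\ell m}$. We use the following standard fact \cite{BMS,MV26}.
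\begin{enumerate}
\item[(Q)] For $\varphi\in\cP$, the norms $\|T_N\varphi\|$ are bounded and the spectral measure of $T_N\varphi$ converges to the law of $\varphi$.
\end{enumerate}
The vorticity field of a matrix $X$ is $\omega_X=\sum_{\ell,m}\tau(XT_{\ell m})Y_{\ell m}$. The Euler--Zeitlin system is
\begin{equation}\label{eq:zeitlin}
\dot X=\Xi_0(X):=\frac{\ii}{\hbar}[\Delta_N^{-1}X,X],\qquad \hbar=\frac{2}{\sqrt{N^2-1}} .
\end{equation}
It conserves $\Phi(\omega_X)$ and is Hamiltonian on each coadjoint orbit.

Throughout, $\mu$ is a compactly supported probability measure on $\R$ with mean zero that is not a point mass. We fix traceless Hermitian matrices $D_N$ with $\|D_N\|\leq K$ whose spectral measures converge to $\mu$. The orbit $\cO_N=\{UD_NU^*:U\in\mathrm U(N)\}$ carries the normalized Liouville measure $\PP_N$, which is the image of Haar measure. For $X\in\cO_N$, the field $\omega_X$ lies in
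\[
\cB=\{\omega\in L^2_0:\|\omega\|_2\le K\},\qquad d(\omega,\omega')=\|\omega-\omega'\|_{H^{-1}} .
\]
The metric $d$ is the $L^2$ distance between velocity fields. It induces the weak topology on $\cB$, so $\cB$ is compact, and $\Phi$ is continuous on $\cB$.

\subsection{Miller--Robert--Sommeria theory}
Consider couplings $\rho=\dd x\,\rho_x(\dd t)$ of $\dd x$ and $\mu$. Let $\IB(\omega)$ be the least relative entropy, with respect to $\dd x\otimes\mu$, of a coupling with $\int t\,\rho_x(\dd t)=\omega(x)$. The function $\IB$ is convex. Since sublevel sets of relative entropy are weakly compact in $L^1$, the minimum is attained when finite and $\IB$ is weakly lower semicontinuous. An \emph{MRS equilibrium} at $\xi\in\R^4$ is a minimizer of $\IB$ on $\{\Phi=\xi\}$ with finite value. The \emph{MRS mean-field equations} ask for a relative stream function $\tilde\varphi$ of $\omega$ and a finite measure $\mu_0$ with compact support such that
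\begin{equation}\label{eq:MRS}
\omega=\frac{Z'}{Z}(\tilde\varphi),\qquad Z(s)=\int e^{st}\mu_0(\dd t),\qquad \mu=w\mu_0,\qquad w(t)=\int\frac{e^{t\tilde\varphi}}{Z(\tilde\varphi)}\,\dd x .
\end{equation}

\section{Large deviations on coadjoint orbits}\label{sec:ldp}
For $a\in\R^N$ define
\[
\lambda_N(a)=\frac1{N^2}\log\int\exp\Bigl(N\sum_ia_iX_{ii}\Bigr)\PP_N(\dd X).
\]
The theorem of Guionnet and Zeitouni \cite{GZ}, also recalled in \cite{BGH,MM}, gives the following.
\begin{enumerate}
\item[(GZ)] If the entries of $a=a^N$ are uniformly bounded and their empirical measures converge to $\nu$, then $\lambda_N(a)$ converges to a limit that depends only on $\nu$ and $\mu$. This holds whether or not $D_N$ is traceless.
\end{enumerate}
For a bounded function $\varphi$ with law $\nu$ we denote the limit by $\Lambda(\varphi)$. A \emph{sample} of a pair $(\varphi,\chi)$ of bounded functions is a uniformly bounded sequence of pairs $(a,v)\in\R^N\times\R^N$ whose joint empirical measures converge to the law of $(\varphi,\chi)$. Then $\lambda_N(a+tv)\to\Lambda(\varphi+t\chi)$ for all $t$.

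Let $\E_a$ be the expectation under $\PP_N$ tilted by $\exp(N\sum a_iX_{ii})$. Put $m_i^{(k)}=\E_a(X^k)_{ii}$ and $m_i=m_i^{(1)}$. The function $\lambda_N$ is convex, with $\partial_i\lambda_N=m_i/N$ and $|m_i|\le K$. Hence $\Lambda$ is convex and $K$-Lipschitz in the $L^1$ norm, and it extends to $L^1$. It is unchanged when a constant is added to $\varphi$, and $\Lambda\geq\Lambda(0)=0$ by Jensen's inequality.

\subsection{Differentiability of the free energy}
We begin with two facts at finite $N$. The first is the identity behind the Calogero--Dunkl equations for the HCIZ integral, see e.g.\ \cite{EKR}.

\begin{lemma}\label{lem:finiteN}
For $i\ne j$ and $k\geq0$,
\begin{equation}\label{eq:ward}
m_i^{(k)}-m_j^{(k)}=N(a_i-a_j)\,\E_a\bigl[(X^k)_{ij}X_{ji}\bigr].
\end{equation}
In particular, the $m_i$ are ordered like the $a_i$. If the $a_i$ are distinct, then for all $v\in\R^N$,
\begin{equation}\label{eq:variance}
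0\le\partial_t^2\lambda_N(a+tv)\big|_{t=0}\le\frac1{N^2}\sum_{i<j}\Bigl(\frac{v_i-v_j}{a_i-a_j}\Bigr)^2 .
\end{equation}
\end{lemma}
\begin{proof}
The derivative of a smooth function along $X\mapsto[B,X]$ has $\PP_N$-mean zero for skew-Hermitian $B$, and by complex linearity for all $B$. Let $B$ be the matrix unit $E_{ij}$. The derivative of $(X^k)_{ij}$ is $(X^k)_{jj}-(X^k)_{ii}$, and that of $\sum a_lX_{ll}$ is $(a_i-a_j)X_{ji}$. Applying this to $(X^k)_{ij}\exp(N\sum a_lX_{ll})$ gives \eqref{eq:ward}.

For \eqref{eq:variance} we may assume that $a_1<\dots<a_N$ and, by continuity, that $D_N$ has distinct eigenvalues $d_1<\dots<d_N$. The HCIZ formula \cite{IZ} reads
\[
N^2\lambda_N(a)=\log\det(e^{Na_id_k})_{i,k}-\sum_{i<j}\log(a_j-a_i)+\text{const}.
\]
It therefore suffices to show that the first term is concave. A nonzero element of the span of the functions $e^{Nd_ks}$ has at most $N-1$ real zeros, counted with multiplicity. Let $p_j$ be the element with $p_j(a_i)=\delta_{ij}$. Its zeros are exactly the $a_i$ with $i\neq j$, and they are simple. So for $i>j$ the sign of $p_j'(a_i)$ is $(-1)^{i-j}$ and the sign of $p_i'(a_j)$ is $(-1)^{i-j-1}$. Expressing the determinant in the basis $(p_j)$ gives
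\[
\partial_i\partial_j\log\det=-p_j'(a_i)\,p_i'(a_j)>0,\qquad i\neq j .
\]
Adding $t$ to all $a_i$ multiplies the determinant by $e^{Nt\sum d_k}$, so the rows of the Hessian sum to zero. A symmetric matrix with these two properties is negative semidefinite.
\end{proof}

\begin{lemma}\label{lem:diff}
The function $\Lambda$ is Gateaux differentiable at every bounded $\varphi$. Its gradient is $F_\nu(\varphi)$, where $F_\nu\colon\R\to[-K,K]$ is nondecreasing and depends only on $\mu$ and on the law $\nu$ of $\varphi$.
\end{lemma}
\begin{proof}
Since $\Lambda$ is convex and continuous on $L^1$, it suffices to show that its subgradient $\omega$ at $\varphi$ is unique and of the stated form. We have $|\omega|\leq K$. If $\varphi'$ has the same law as $\varphi$, then $\Lambda(\varphi')=\Lambda(\varphi)$, so $\langle\omega,\varphi'\rangle\le\langle\omega,\varphi\rangle$. Exchanging sets of equal area shows that $\omega$ and $\varphi$ are similarly ordered. Hence $\omega$ is a nondecreasing function of $\varphi$, provided it is constant on each level set $A$ of $\varphi$ of positive area.

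Let $\chi$ be supported in such a set $A$, with mean zero and $|\chi|\le1/2$. Choose a sample $(a,v)$ of $(\varphi,\chi)$ such that $a$ is constant on a set $\mathcal A$ of $n$ indices, $v$ is supported in $\mathcal A$, $\sum v_i=0$ and $|v_i|\le1$. By \eqref{eq:ward} at the point $a+tv$,
\[
\partial_t\lambda_N(a+tv)=\frac1{2Nn}\sum_{i,j\in\mathcal A}(v_i-v_j)(m_i-m_j)=\frac t{2n}\sum_{i,j\in\mathcal A}(v_i-v_j)^2\,\E_{a+tv}|X_{ij}|^2 .
\]
Since $\sum_j|X_{ij}|^2\le K^2$, this is at most $2K^2|t|$ in absolute value. Thus $\Lambda(\varphi+t\chi)-\Lambda(\varphi)=O(t^2)$ and $\langle\omega,\chi\rangle=0$. So $\omega$ is constant on $A$.

Finally, let $g$ be $1$-Lipschitz and let $a$ be a sample of $\varphi$ with distinct entries. By \eqref{eq:variance}, the second derivative of $t\mapsto\lambda_N(a+tg(a))$ lies in $[0,2]$ for $|t|\le1/2$. The limit $\Lambda(\varphi+tg(\varphi))$ is therefore differentiable at $t=0$. This determines $\langle\omega,g(\varphi)\rangle$ for all such $g$ in terms of $\nu$ and $\mu$, and hence it determines $\omega$.
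\end{proof}

\subsection{The entropy}
The \emph{entropy} of $\omega\in L^2_0$ is $-I(\omega)$, where
\[
I(\omega)=\sup_{\varphi}\bigl(\langle\varphi,\omega\rangle-\Lambda(\varphi)\bigr).
\]
The supremum is the same over $\cP$, $L^\infty$ or $L^2_0$. The function $I$ is convex and weakly lower semicontinuous, and it is infinite unless $|\omega|\le K$. It vanishes only at $\omega=0$, because $\nabla\Lambda(0)=0$.

\begin{theorem}\label{th:ldp}
Under $\PP_N$, the field $\omega_X$ satisfies a large deviation principle in $(\cB,d)$ with speed $N^2$ and rate function $I$.
\end{theorem}
\begin{proof}
For $\varphi\in\cP$ and large $N$ we have $N^2\langle\varphi,\omega_X\rangle=N\Tr(XT_N\varphi)$. Diagonalizing $T_N\varphi$ and using (Q) and (GZ) gives
\[
\frac1{N^2}\log\int e^{N^2\langle\varphi,\omega_X\rangle}\,\PP_N(\dd X)\longrightarrow\Lambda(\varphi).
\]
By Lemma~\ref{lem:diff}, $\Lambda$ is finite and differentiable on each finite-dimensional subspace of $\cP$. The G\"artner--Ellis theorem \cite[Theorem 2.3.6]{DZ} thus applies to any finite set of coefficients of $\omega_X$. The topology of the compact set $\cB$ is that of coefficientwise convergence, so the Dawson--G\"artner theorem \cite[Theorem 4.6.1]{DZ} gives the claim.
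\end{proof}

We next examine where the entropy is finite. Let $q_\varphi$ and $q_\mu$ be the quantile functions of $\varphi$ and $\mu$, and set
\[
M(\varphi)=\int_0^1q_\varphi q_\mu\,\dd u,\qquad \cK=\{\omega\in L^2_0:\langle\varphi,\omega\rangle\le M(\varphi)\text{ for all }\varphi\in L^\infty\}.
\]
The convex set $\cK$ contains $0$. By the Hardy--Littlewood inequality, it contains every function with law $\mu$.

\begin{lemma}\label{lem:domain}
\begin{enumerate}
\item If $\omega\in\cK$ and $0\le\theta<1$, then $I(\theta\omega)<\infty$.
\item If $\langle\varphi,\omega\rangle\ge M(\varphi)$ for some nonconstant bounded $\varphi$, then $I(\omega)=\infty$.
\end{enumerate}
\end{lemma}
\begin{proof}
It suffices to consider $\varphi$ of mean zero. The function $u\mapsto\int_u^1q_\mu$ is concave and positive on $(0,1)$, so it is at least $2c_\mu u(1-u)$ for some $c_\mu>0$. Integration by parts gives
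\[
M(\varphi)\ge2c_\mu\int u(1-u)\,\dd q_\varphi(u)=c_\mu\iint|\varphi(x)-\varphi(y)|\,\dd x\,\dd y\ge c_\mu\|\varphi\|_1 .
\]
Let $a$ be a sample of $\varphi$ with $\sum a_i=0$, and let $A=\operatorname{diag}(a)$. The maximum $M_N$ of $\tau(AX)$ over $\cO_N$ converges to $M(\varphi)$.

(1) For $r\le1$, a volume comparison in $\C^{N\times N}$ shows that $\mathrm U(N)$ is covered by $(3/r)^{2N^2}$ operator norm balls of radius $r$ with centers in $\mathrm U(N)$. Each of them has Haar measure at least $(r/3)^{2N^2}$. Conjugating a maximizer by the unitaries within $r$ of the identity, we obtain
\[
\Lambda(\varphi)\ge M(\varphi)-2rK\|\varphi\|_1-2\log(3/r).
\]
If $2rK\le(1-\theta)c_\mu$, it follows that $I(\theta\omega)\le2\log(3/r)$.

(2) Let $B=[A,X]$. The function $r\mapsto\tau(Ae^{rB}Xe^{-rB})$ has derivative $\tau(B^*B)$ at zero, and its second derivative is bounded by $4K\|A\|\tau(B^*B)$. Hence
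\[
M_N-\tau(AX)\ge\frac{\tau(B^*B)}{8K\|A\|}.
\]
For $t>0$, \eqref{eq:ward} gives
\[
\E_{ta}\tau(B^*B)=\frac1{tN^2}\sum_{i,j}(a_i-a_j)(m_i-m_j)=\frac2t\,\E_{ta}\tau(AX).
\]
By convexity, $\E_{ta}\tau(AX)$ converges to $h(t)=\partial_t\Lambda(t\varphi)$. So $M(\varphi)-h(t)\ge h(t)/(Ct)$ for a constant $C$, that is, $M(\varphi)-h(t)\ge M(\varphi)/(1+Ct)$. Since $M(\varphi)>0$, we conclude that $I(\omega)\ge\int_0^\infty(M(\varphi)-h(t))\,\dd t=\infty$.
\end{proof}

\section{Derivation of the equilibrium equations}\label{sec:equilibria}
For $\xi\in\R^4$, let $I_*(\xi)$ be the infimum of $I$ on $\{\Phi=\xi\}$. We call $\xi$ \emph{admissible} if $I_*(\xi)<\infty$. The set $\cE(\xi)$ of minimizers is then nonempty and compact, and we call its elements \emph{Zeitlin equilibria}.

\subsection{The variational problem}
Both lemmas below use the multiplier rule in Appendix~\ref{app:multiplier}. The first shows that the theory covers every bounded initial condition with nontrivial dynamics.

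\begin{lemma}\label{lem:admissible}
If $\omega_0$ has law $\mu$ and is not a relative equilibrium, then $\Phi(\omega_0)$ is admissible.
\end{lemma}
\begin{proof}
Let $\cJ(\omega)=\inf\{\theta>0:\omega\in\theta\cK\}$ on $\cK$, and $\cJ=\infty$ elsewhere. Suppose that $\Phi(\omega_0)$ is not admissible. By Lemma~\ref{lem:domain}(1), $\omega_0$ then minimizes $\cJ$ on its level set of $\Phi$, with $\cJ(\omega_0)=1$. Lemma~\ref{lem:multiplier} gives $(\alpha,\beta,\gamma)\ne0$ with
\[
\langle\varphi,\omega'-\omega_0\rangle\le\alpha(\cJ(\omega')-1)\le0\qquad\text{for all }\omega'\in\cK .
\]
The choice $\omega'=0$ shows that $(\beta,\gamma)\neq0$. Now take $\omega'=\omega_0\circ g_t$, where $g_t$ is the flow of $\nabla^\perp\chi$ for a smooth $\chi$. Since $\varphi\in C^1$, we may differentiate at $t=0$ and find $\int\omega_0\nabla\varphi\cdot\nabla^\perp\chi\,\dd x=0$. Thus $\omega_0$ is a relative equilibrium.
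\end{proof}

\begin{lemma}\label{lem:EL}
Suppose that $\omega$ is not linear and that $I(\omega)<\infty$. If $\omega$ is a Zeitlin equilibrium, then it has a relative stream function $\varphi$ such that
\begin{equation}\label{eq:meanfield}
\omega=F_\nu(\varphi),\qquad \nu=\text{law of }\varphi .
\end{equation}
If $\omega$ is an MRS equilibrium, then it solves \eqref{eq:MRS}.
\end{lemma}
\begin{proof}
Apply Lemma~\ref{lem:multiplier} with $\cJ=I$ or $\cJ=\IB$, and suppose that $\alpha=0$. Then $\varphi$ is nonconstant, because $\omega$ is not linear, and $\omega$ maximizes $\langle\varphi,\cdot\rangle$ on $\{\cJ<\infty\}$. We claim that this maximum is at least $M(\varphi)$. Write $\varphi=q_\varphi(u)$ with $u\colon S^2\to[0,1]$ measure preserving. For $I$, use the functions $\theta q_\mu(u)$ with $\theta\uparrow1$. For $\IB$, divide $[0,1]$ into $n$ equal intervals and couple $x$ with $q_\mu(u')$, where $u'$ is uniform on the interval containing $u(x)$. This coupling has relative entropy at most $\log n$, and we let $n\to\infty$. The claim contradicts Lemma~\ref{lem:domain}(2).

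We may thus take $\alpha=1$, so that $\varphi$ is a subgradient of $\cJ$ at $\omega$. For $\cJ=I$, Legendre duality and Lemma~\ref{lem:diff} give \eqref{eq:meanfield}. For $\cJ=\IB$, the coupling attaining $\IB(\omega)$ solves the entropic transport problem with the bounded cost $-t\varphi(x)$. Its density therefore has the form $e^{t\varphi(x)+f(x)+g(t)}$, see \cite{RT}. With $\mu_0=e^g\mu$, the marginal conditions give \eqref{eq:MRS}.
\end{proof}

\subsection{The role of the Casimirs}
To see how $F_\nu$ is tied to $\mu$, we introduce the averaged difference quotient
\[
\partial_\nu g(s)=\int\frac{g(s)-g(s')}{s-s'}\,\nu(\dd s').
\]

\begin{lemma}\label{lem:hierarchy}
Let $\nu$ be compactly supported and absolutely continuous, and let $F=F_\nu$. There are probability measures $\mu_s$ with $\int\mu_s\,\nu(\dd s)=\mu$ whose moments $F_k(s)=\int t^k\mu_s(\dd t)$ satisfy
\begin{equation}\label{eq:hierarchy}
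F_0=1,\qquad F_{k+1}=FF_k+\partial_\nu F_k\qquad\nu\text{-a.e.},
\end{equation}
with absolutely convergent integrals.
\end{lemma}
\begin{proof}
Let $\varrho$ be the density of $\nu$. Draw $a_1,\dots,a_N$ independently from $\nu$, then draw $X$ from the tilted measure, and write $\bar\E$ for the joint expectation. The formula $g\otimes f\mapsto\bar\E[g(a_1)f(X)_{11}]$ defines a probability measure on $\R^2$. Its marginals are $\nu$ and, by exchangeability, the spectral measure of $D_N$. Along a subsequence it converges to some $\nu(\dd s)\mu_s(\dd t)$. We multiply the identity
\begin{equation}\label{eq:row}
(X^{k+1})_{11}=(X^k)_{11}X_{11}+\sum_{j\neq1}(X^k)_{1j}X_{j1}
\end{equation}
by a continuous function of $a_1$, take expectations, and pass to the limit term by term.

\emph{The diagonal term.} We show that $\bar\E|X_{11}-F(a_1)|\to0$. Since $\partial m_1/\partial a_1=N\Var_a(X_{11})$ and $|m_1|\leq K$, integration in $a_1$ gives
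\[
\bar\E\Var_a(X_{11})\le2KR/N+K^2\nu(\varrho>R)\qquad\text{for every }R>0 .
\]
So $X_{11}$ may be replaced by $m_1$. Almost surely, the empirical measures of the $a_i$ converge to $\nu$. Convexity and Lemma~\ref{lem:diff} then give $\frac1N\sum g(a_i)m_i\to\int gF\,\dd\nu$ for all Lipschitz $g$. Moreover, $m_i$ is a bounded nondecreasing function of $a_i$. By Helly's theorem, and since $\nu$ has no atoms, $\frac1N\sum|m_i-F(a_i)|\to0$. Exchangeability gives the claim.

\emph{Distant indices.} Let $\chi(s,s')$ be continuous and vanish near the diagonal. By \eqref{eq:ward}, exchangeability and the law of large numbers,
\begin{align*}
\bar\E\sum_{j\ne1}\chi(a_1,a_j)(X^k)_{1j}X_{j1}&=\bar\E\frac1{N^2}\sum_{i\ne j}\chi(a_i,a_j)\frac{m^{(k)}_i-m^{(k)}_j}{a_i-a_j}\\
&\longrightarrow\iint\chi(s,s')\frac{F_k(s)-F_k(s')}{s-s'}\,\nu(\dd s)\,\nu(\dd s').
\end{align*}
By the Cauchy--Schwarz inequality the left side is bounded by $K^{k+1}\sup|\chi|$. Hence the difference quotient belongs to $L^1(\nu\otimes\nu)$.

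\emph{Nearby indices.} Using Cauchy--Schwarz again, \eqref{eq:hierarchy} follows from \eqref{eq:row} once we show
\begin{equation}\label{eq:near}
\lim_{\varepsilon\to0}\limsup_{N\to\infty}\ \bar\E\frac1N\sum_{i\ne j}\mathbf 1_{|a_i-a_j|\le\varepsilon}|X_{ij}|^2=0 .
\end{equation}
Fix $\theta>0$. Call $i$ \emph{good} if, for every $r\ge1$, fewer than $r$ other points lie within $\theta r/N$ of $a_i$. The Hardy--Littlewood maximal function $\varrho^*$ is finite almost everywhere. Given $a_i=s$, the probability that $i$ is not good is at most
\[
\sum_{r\geq1}\binom Nr\Bigl(\frac{2\theta r\varrho^*(s)}N\Bigr)^r\le\sum_{r\geq1}\bigl(2e\theta\varrho^*(s)\bigr)^r .
\]
So the unconditional probability is bounded, uniformly in $N$, by a number $p(\theta)$ that tends to zero with $\theta$. The indices $i$ that are not good contribute at most $K^2p(\theta)$ to \eqref{eq:near}.

Now relabel the points in increasing order. For good $i$ we have $|a_{i\pm r}-a_i|\ge\theta r/N$, so \eqref{eq:ward} gives
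\[
\E_a|X_{i,i\pm r}|^2\le\frac{|m_{i\pm r}-m_i|}{\theta r}.
\]
By monotonicity, $\sum_i|m_{i\pm r}-m_i|\le2Kr$. Put $\varepsilon'=2\sup_s\nu([s-\varepsilon,s+\varepsilon])$. With probability tending to one, $|a_i-a_j|\le\varepsilon$ implies $|i-j|\le\varepsilon'N$. The good indices then contribute at most $4K\varepsilon'/\theta$. Letting $\varepsilon\to0$ and then $\theta\to0$ proves \eqref{eq:near}.
\end{proof}

\subsection{The microcanonical limit}
Let $\PP_{N,\delta}$ be $\PP_N$ conditioned on the shell
\[
\Sigma_{N,\delta}=\{X\in\cO_N:|\Phi(\omega_X)-\xi|<\delta\}.
\]
This measure is invariant under \eqref{eq:zeitlin} and fixes every Casimir exactly. As in the lattice theory \cite{BET}, we let $N\to\infty$ first and $\delta\to0$ afterwards. This gives the first main result.

\begin{theorem}\label{th:micro}
Let $\xi$ be admissible.
\begin{enumerate}
\item For every $\varepsilon>0$ there are $\kappa,\delta_0>0$ such that, for each $\delta\in(0,\delta_0)$ and all large $N$,
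\[
\PP_{N,\delta}\bigl(d(\omega_X,\cE(\xi))\ge\varepsilon\bigr)\le e^{-\kappa N^2}.
\]
\item Every $\omega\in\cE(\xi)$ is a relative equilibrium of the Euler equations. Unless it is linear, it solves the mean-field equation \eqref{eq:meanfield}.
\item If the measure $\nu$ in \eqref{eq:meanfield} is absolutely continuous, then
\begin{equation}\label{eq:casimirs}
\int(F_\nu+\partial_\nu)^k1\,\dd\nu=\int t^k\,\mu(\dd t),\qquad k=1,2,\dots
\end{equation}
\end{enumerate}
\end{theorem}
\begin{proof}
Let $A=\{\omega\in\cB:d(\omega,\cE(\xi))\ge\varepsilon\}$. By compactness and lower semicontinuity, the infimum of $I$ on $A\cap\{|\Phi-\xi|\le\delta\}$ increases to the infimum on $A\cap\{\Phi=\xi\}$ as $\delta\downarrow0$, and the latter exceeds $I_*(\xi)$. So for some $\kappa>0$ and all small $\delta$, the former is at least $I_*(\xi)+2\kappa$. Theorem~\ref{th:ldp} bounds the probability of this closed set from above, and it gives $\PP_N(\Sigma_{N,\delta})\ge e^{-N^2(I_*(\xi)+o(1))}$. This proves (1). Part (2) follows from Lemma~\ref{lem:EL}, since linear functions are relative equilibria. Part (3) follows from Lemma~\ref{lem:hierarchy}.
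\end{proof}

\begin{remark}\label{rem:compare}
In \eqref{eq:MRS}, the local moments of the vorticity are $Z^{(k)}/Z=(Z'/Z+\frac{\dd}{\dd s})^k1$, evaluated at $s=\tilde\varphi(x)$. MRS theory therefore satisfies \eqref{eq:casimirs} with the derivative $\frac{\dd}{\dd s}$ in place of $\partial_\nu$. In Zeitlin's model, the fluctuations on one streamline are coupled to those on all the others.
\end{remark}

\section{Comparison with Miller--Robert--Sommeria theory}\label{sec:comparison}
Different equations may still share solutions, so Remark~\ref{rem:compare} does not show that the equilibria differ. In the next two lemmas we assume that $\omega$ solves both \eqref{eq:meanfield} and \eqref{eq:MRS}, and that it is not monotone zonal.

\begin{lemma}\label{lem:proportional}
We have $\tilde\varphi=c\varphi$ for some $c>0$. The law $\nu$ of $\varphi$ is absolutely continuous, its support is an interval $J=[s_-,s_+]$, and its density is at least some $\varrho_0>0$ on $J$.
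\end{lemma}
\begin{proof}
The function $Z'/Z$ is analytic and strictly increasing on $\R$, and
\[
-\Delta\tilde\varphi=\tilde\beta\,(Z'/Z)(\tilde\varphi)+2\tilde\gamma\cdot x .
\]
By elliptic regularity \cite{Mo}, $\tilde\varphi$ is real analytic, and hence so are $\omega$, $\psi$ and $\varphi$. Neither $\varphi$ nor $\tilde\varphi$ is constant, and they are similarly ordered. If $\varphi(x)=\varphi(y)$ and $\tilde\varphi(x)<\tilde\varphi(y)$, then $\varphi$ is constant on the nonempty open set $\{\tilde\varphi(x)<\tilde\varphi<\tilde\varphi(y)\}$, which is impossible. So $\tilde\varphi$ is a function of $\varphi$.

We have $\beta\neq0$, since $\omega$ is not monotone zonal. Suppose that $\varphi$ and $\tilde\varphi$ are linearly independent. Then $\tilde\beta\varphi-\beta\tilde\varphi=n\cdot x$ with $n\ne0$, and so $n\cdot x=g(\varphi)$ for some function $g$. The image under $\varphi$ of a circle $\{n\cdot x=\text{const}\}$ is an interval on which $g$ is constant. This interval is a point, as $n\cdot x$ is not constant on any open set. Thus $\varphi$ is a continuous injective function of $n\cdot x$, and $\omega$ is monotone zonal, a contradiction. Hence $\tilde\varphi=c\varphi$, and $c>0$ by the ordering.

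Since $\nabla\varphi\neq0$ almost everywhere, $\nu$ is absolutely continuous. Put $r(s)=\min(s-s_-,s_+-s)$. As $\varphi\in C^2$, we have $|\nabla\varphi|\le C\sqrt{r(\varphi)}$, and each of the sets $\{\varphi>s\}$ and $\{\varphi<s\}$ contains a disc of radius $\sqrt{r(s)}/C$. By the isoperimetric inequality, $\{\varphi=s\}$ has length at least $\sqrt{r(s)}/C'$. The coarea formula now gives the lower bound on the density.
\end{proof}

Put $Z_c(s)=Z(cs)$. By Lemma~\ref{lem:proportional}, $F_\nu$ agrees $\nu$-a.e.\ with $F=Z_c'/(cZ_c)$, which is meromorphic in the whole plane. This is the property of MRS theory that we exploit. Write $G_\nu(s)=\int(s-s')^{-1}\nu(\dd s')$, define $G_\mu$ in the same way, and set
\[
b(s)=F(s)+G_\nu(s),\qquad s\in\C\setminus J .
\]
The following lemma is a version of Matytsin's inversion relation \cite{Ma}.

\begin{lemma}\label{lem:inversion}
There are an open rectangle $Q\supset[-K,K]$ and a holomorphic function $h$ on $Q$, real on the real axis, such that $g=G_\mu-h$ satisfies
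\[
g(z)\notin J\quad\text{and}\quad b(g(z))=z\qquad\text{for all }z\in Q\setminus\supp\mu .
\]
\end{lemma}
\begin{proof}
\emph{Step 1: the function $b$ near $J$.} Let $s=s_1+\ii s_2$ be close to $J$. If $s_1\in J$ and $s_2\ne0$, then
\[
-\operatorname{sign}(s_2)\operatorname{Im}G_\nu(s)\ge\varrho_0\arctan\frac{|J|}{2|s_2|}\geq\varrho_0,
\]
while $\operatorname{Im}F(s)=O(s_2)$. If $s_1>s_+$, then $\operatorname{Re}G_\nu(s)\ge\varrho_0\log(|s-s_-|/|s-s_+|)$, which is large. Likewise, $\operatorname{Re}G_\nu(s)$ is large and negative if $s_1<s_-$.

Let $Q=\{|\operatorname{Re}z|<K+1,\ |\operatorname{Im}z|<\varrho_0/2\}$, and let $U\supset J$ be a sufficiently small open rectangle, symmetric about $\R$. Then $Z_c\neq0$ on $\overline U$, and $b$ takes no value in $Q$ on $\overline U\setminus J$. Let $z\in Q$. As $s$ runs counterclockwise around $\partial U$, the point $b(s)-z$ lies successively in the right, lower, left and upper half-planes. Its winding number is therefore $-1$.

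\emph{Step 2: a factorization.} Let $\mu_s$ be as in Lemma~\ref{lem:hierarchy}. For $z$ in the connected set $D=\C\setminus\supp\mu$ define
\[
G(s,z)=\int\frac{\mu_s(\dd t)}{z-t}\quad(\text{for a.e.\ }s\in J),\qquad
Y(s,z)=1-\int\frac{G(s',z)}{s-s'}\,\nu(\dd s')\quad(s\notin J).
\]
The function $Y$ is holomorphic on $(\C\setminus J)\times D$, with
\begin{equation}\label{eq:Y}
|Y-1|\le\frac1{\dist(s,J)\dist(z,\supp\mu)},\qquad Y=1-\frac{G_\mu(z)}s+O(s^{-2})\quad(s\to\infty).
\end{equation}
By the maximum principle, $\partial_\nu$ is a bounded operator on the bounded holomorphic functions on $U$. By \eqref{eq:hierarchy}, the $F_k$ thus extend holomorphically to $U$ with $|F_k|\le C^k$. For large $|z|$, the function $G(\cdot,z)=\sum_k F_kz^{-k-1}$ is therefore holomorphic and zero-free on $U$, and $(z-F)G-1=\partial_\nu G$. On $U\setminus J$ this equation reads
\[
(z-b(s))\,G(s,z)=Y(s,z).
\]
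Let $B(s,z)=Z_c(s)(z-b(s))$, which is holomorphic for $s\notin J$. For large $|z|$, the quotient $B/Y$ extends to an entire function of $s$. Indeed, it equals $Z_c/G$ on $U$, and $Y\neq0$ outside $U$ by \eqref{eq:Y}. For arbitrary $(s,z)\in\C\times D$ put
\[
\Theta(s,z)=\frac1{2\pi\ii}\oint_{|s'|=R}\frac{B(s',z)}{Y(s',z)}\frac{\dd s'}{s'-s}.
\]
By \eqref{eq:Y}, this is independent of large $R$ and holomorphic on $\C\times D$. For large $|z|$ it is the entire extension of $B/Y$. The identity theorem in $z$ now gives, for all $z\in D$,
\begin{equation}\label{eq:factor}
\Theta Y=B\quad(s\notin J),\qquad \Theta G=Z_c\quad(\text{for a.e.\ }s\in J).
\end{equation}

\emph{Step 3: counting zeros.} Let $z\in Q\cap D$. The second identity in \eqref{eq:factor} and continuity give $|\Theta(s,z)|\ge Z_c(s)\dist(z,\supp\mu)>0$ on $J$. By the first identity and Step 1, neither $\Theta(\cdot,z)$ nor $Y(\cdot,z)$ vanishes on $\overline U\setminus J$. So $\Theta(\cdot,z)$ has no zeros in $\overline U$, and
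\[
\frac1{2\pi\ii}\oint_{\partial U}s^n\,\frac{\partial_sY}{Y}\,\dd s=\frac1{2\pi\ii}\oint_{\partial U}\frac{s^n\,b'(s)}{b(s)-z}\,\dd s,\qquad n=0,1 .
\]
For $n=0$ the right side is $-1$. For $n=1$ we call it $h(z)$; it is holomorphic on $Q$ and real for real $z$. By \eqref{eq:Y}, the integrals on the left become $0$ and $G_\mu(z)$ when $\partial U$ is replaced by a large circle. The argument principle shows that $Y(\cdot,z)$ has exactly one zero outside $U$, located at $g(z)=G_\mu(z)-h(z)$. Hence $B(g(z),z)=0$. The function $g$ is not constant, since $G_\mu$ is not entire. So $Z_c\circ g$ has only isolated zeros, and $b(g(z))=z$ follows.
\end{proof}

We can now prove the second main result. Let $t_+=\max\supp\mu$ and $K_\mu=\max_{t\in\supp\mu}|t|$, and consider the following conditions.
\begin{enumerate}
\item[(A)] The support of $\mu$ has an isolated point.
\item[(B)] There is a $C$ such that $r/C\le\mu([t_+-r,t_+])\le Cr$ for all small $r>0$.
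\end{enumerate}
If $\mu$ is the law of an initial vorticity $\omega_0$, then (A) holds whenever $\omega_0$ takes finitely many values. Condition (B) holds whenever $\omega_0\in C^2$ has only nondegenerate global maxima, which is an open and dense condition.

\begin{theorem}\label{th:notMRS}
Assume \textup{(A)} or \textup{(B)}.
\begin{enumerate}
\item Every common solution of \eqref{eq:meanfield} and \eqref{eq:MRS} is monotone zonal. In particular, so is every function that is both a Zeitlin equilibrium and an MRS equilibrium.
\item Let $\xi=(E,l)$ be admissible, with energy $E>K_\mu|l|/2$. Then no Zeitlin equilibrium at $\xi$ is an MRS equilibrium. Moreover, there are $\varepsilon,\kappa>0$ such that, for each small $\delta$ and all large $N$, the field $\omega_X$ lies within $\varepsilon$ of an MRS equilibrium at $\xi$ with $\PP_{N,\delta}$-probability at most $e^{-\kappa N^2}$.
\end{enumerate}
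\end{theorem}
\begin{proof}
Suppose that a common solution is not monotone zonal, and let $g$ be as in Lemma~\ref{lem:inversion}.

\emph{Case} (A). At an isolated point $t_0$ of $\supp\mu$, the function $g$ has a pole. It maps small punctured discs around $t_0$ onto punctured neighborhoods of infinity. Hence $b(s)\to t_0$, and thus $F(s)\to t_0$, as $s\to\pm\infty$. This is impossible because $F$ is strictly increasing on $\R$.

\emph{Case} (B). We first show that near $t_+$ the measure $\mu$ has a density that extends to a nonconstant entire function. As $\zeta\downarrow0$, condition (B) shows that $g(t_++\zeta)$ is real and comparable to $\log(1/\zeta)$. Every large $s>0$ is therefore equal to $g(t_++\zeta)$ with $0<\zeta\le e^{-\eta s}$, for a fixed $\eta>0$. So $F(s)=t_+-G_\nu(s)+O(e^{-\eta s})$. Integration gives, for some $C_0>0$,
\begin{equation}\label{eq:laplace}
e^{-ct_+s}Z_c(s)=C_0\exp\Bigl(-c\int\log(s-s')\,\nu(\dd s')\Bigr)\bigl(1+O(e^{-\eta s})\bigr),\qquad s\to+\infty .
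\end{equation}
The left side equals $\int e^{-cs(t_+-t)}w(t)^{-1}\mu(\dd t)$, which is comparable to $1/s$ by (B). Hence $c=1$.

The main term in \eqref{eq:laplace} is then a series $\sum_{n\ge0}k_ns^{-n-1}$ that converges for large $|s|$, with $k_0=C_0$. It is the Laplace transform of $k(r)=\sum k_nr^n/n!$, an entire function of exponential type. Let $\sigma$ be the image of $\mu_0$ under $t\mapsto t_+-t$, minus $k(r)\,\dd r$. By \eqref{eq:laplace}, the entire function
\[
s\mapsto\int_{[0,\eta]}e^{s(\eta-r)}\,\sigma(\dd r)
\]
is bounded on the positive real axis. It is also of exponential type and bounded for $\operatorname{Re}s\le0$. By the Phragm\'en--Lindel\"of principle in the two remaining quadrants, it is bounded and hence constant. So $\sigma$ vanishes on $[0,\eta)$, and on $(t_+-\eta,t_+]$ the measure $\mu$ has the density
\[
f(t)=w(t)\,k(t_+-t).
\]
The function $f$ is entire and $f_0:=f(t_+)>0$. The function $w$ is of exponential type, and $\log w$ is strictly convex on $\R$ because $\tilde\varphi$ is not constant. By Hadamard's theorem, $w$ has a complex zero. Therefore $f$ is not constant.

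We now show that this is incompatible with Lemma~\ref{lem:inversion}. Near $t_+$ we have $g(z)=-f(z)\log(z-t_+)+p(z)$ with $p$ holomorphic. Thus $u\mapsto g(t_++e^{-u})$ extends from large real $u$ to the holomorphic function
\[
\Gamma(u)=u\,f(t_++e^{-u})+p(t_++e^{-u})
\]
on a half-plane $\operatorname{Re}u>u_0$. For large $u_0$ we have $|\Gamma(u)|\ge f_0|u|/2$, so that $\Gamma$ avoids $J$. The identity $b(\Gamma(u))=t_++e^{-u}$ then holds in the whole half-plane. Consequently, $\Gamma'$ has no zeros there.

On the other hand, $f$ is not constant, so $\zeta f'(t_++\zeta)=\alpha\zeta^n(1+O(\zeta))$ with $\alpha\ne0$ and $n\geq1$. Hence
\[
\Gamma'(u)=f_0+o(1)-\alpha ue^{-nu}(1+o(1))\qquad\text{as }\operatorname{Re}u\to\infty,
\]
uniformly in $\operatorname{Im}u$. The function $ue^{-nu}$ vanishes only once. By Picard's theorem, the equation $\alpha ue^{-nu}=f_0$ therefore has solutions $u_j$ with $|u_j|\to\infty$. They satisfy $\operatorname{Re}u_j=\frac1n\log|\alpha u_j/f_0|\to\infty$. It follows that $\Gamma'(u_j+v)\to f_0(1-e^{-nv})$ locally uniformly in $v$. By Hurwitz's theorem, $\Gamma'$ vanishes near $u_j$ for large $j$. This contradiction proves the first statement in (1). The second follows from Lemma~\ref{lem:EL}.

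For (2), let $\omega$ be a monotone zonal MRS equilibrium. After a rotation, $\omega$ is a nondecreasing function of $y=x_3$, with $|\omega|\le K_\mu$. Then $v(y)=\int_y^1\omega$ satisfies $0\le v\le K_\mu(1-|y|)\leq K_\mu(1-y^2)$, and
\[
H(\omega)=\frac14\int_{-1}^1\frac{v^2}{1-y^2}\,\dd y\le\frac{K_\mu}4\int_{-1}^1v\,\dd y=\frac{K_\mu}2|L(\omega)| .
\]
If $E>K_\mu|l|/2$, the two compact sets of equilibria are thus disjoint and at positive distance. Theorem~\ref{th:micro}(1) completes the proof.
\end{proof}

\section{Stochastic Lie--Poisson dynamics}\label{sec:stoch}
Theorem~\ref{th:micro} has consequences for typical trajectories without any ergodic hypothesis.

\begin{remark}\label{rem:typical}
Let $X_0$ have law $\PP_{N,\delta}$, and let $X_n=\Psi_n(X_0)$, where the $\Psi_n$ are random maps that preserve $\PP_N$ and are independent of $X_0$. For $A\subset\Sigma_{N,\delta}$, the probability that $X_n\in A$ is at most $\PP_N(A)/\PP_N(\Sigma_{N,\delta})=\PP_{N,\delta}(A)$. By a union bound, the following holds with probability at least $1-e^{-\kappa N^2/2}$: for all $1\leq n\le e^{\kappa N^2/2}$ such that $X_n\in\Sigma_{N,\delta}$, the field $\omega_{X_n}$ is within $\varepsilon$ of $\cE(\xi)$. This applies to the flow of \eqref{eq:zeitlin}, which never leaves the shell. It also applies to stochastic Lie--Poisson flows and, for small step sizes, to the midpoint method of \cite{EJLL}, since these are symplectic on $\cO_N$.
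\end{remark}

To treat every initial condition, we combine transport noise with damping along the orbit, in the manner of Arnaudon, De Castro and Holm \cite{ADH}. Let $\Xi_1,\dots,\Xi_r$ be nonzero multiples of vector fields $X\mapsto\ii[T_{\ell m},X]$, including all those with $\ell\le2$. For a smooth $V\colon\R^4\to\R$, put $\mathcal V(X)=V(\Phi(\omega_X))$. With independent Brownian motions $W^k$, consider
\begin{equation}\label{eq:sde}
\dd X_t=\Xi_0(X_t)\,\dd t-\frac{N^2}2\sum_{k=1}^r(\Xi_k\mathcal V)(X_t)\,\Xi_k(X_t)\,\dd t+\sum_{k=1}^r\Xi_k(X_t)\circ\dd W^k_t .
\end{equation}

\begin{theorem}\label{th:langevin}
Let $\cE_V$ be the set of minimizers of $I+V\circ\Phi$. For every $\varepsilon>0$ there is a $\kappa>0$ such that, for all large $N$ and every $X_0\in\cO_N$, the solution of \eqref{eq:sde} satisfies
\[
\lim_{t\to\infty}\PP\bigl(d(\omega_{X_t},\cE_V)\ge\varepsilon\bigr)\le e^{-\kappa N^2}.
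\]
Every element of $\cE_V$ is a Zeitlin equilibrium. If $\xi$ is admissible and $V=n|\cdot-\xi|^2$ with $n$ large, then $\cE_V$ lies within $\varepsilon$ of $\cE(\xi)$.
\end{theorem}
\begin{proof}
All vector fields are tangent to the compact connected manifold $\cO_N$. The generator is
\[
\Xi_0+\frac12\sum_{k=1}^re^{N^2\mathcal V}\,\Xi_k\,e^{-N^2\mathcal V}\,\Xi_k .
\]
Each $\Xi_k$ with $k\ge0$ preserves $\PP_N$, and $\Xi_0\mathcal V=0$. So the probability measure $\PP^V_N$ proportional to $e^{-N^2\mathcal V}\PP_N$ is invariant.

Let $N\ge3$. The complex span of the $T_{\ell m}$ with $\ell\le2$ contains the spin raising and lowering matrices $S_\pm$ and the traceless part of $S_3^2$. The matrix $S_+$ is a combination of all the $E_{j,j+1}$ with nonzero coefficients. These are eigenvectors of $[S_3^2,\cdot]$ with distinct eigenvalues. The generated Lie algebra thus contains each $E_{j,j+1}$, and likewise each $E_{j+1,j}$, so it is $\mathfrak{sl}(N,\C)$. Hence the noise fields alone satisfy H\"ormander's condition on $\cO_N$. The transition probabilities then have jointly smooth densities and full support \cite{IK}. By compactness, Doeblin's condition holds, and the law of $X_t$ converges to $\PP_N^V$ in total variation.

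By Theorem~\ref{th:ldp} and Varadhan's lemma, $\omega_X$ satisfies a large deviation principle under $\PP^V_N$. Its rate function is $I+V\circ\Phi$ minus the minimum value, which gives the estimate. A minimizer of $I+V\circ\Phi$ minimizes $I$ on its own level set of $\Phi$. Finally, for $V=n|\cdot-\xi|^2$ the minimizers satisfy $I+n|\Phi-\xi|^2\le I_*(\xi)$, so their limit points as $n\to\infty$ lie in $\cE(\xi)$.
\end{proof}

For $V=0$, equation \eqref{eq:sde} is a stochastic Lie--Poisson system in the class of \cite{EJLL}, and $\cE_V=\{0\}$. With this noise and no damping, vortex condensates are therefore transient.

\section{Examples}\label{sec:examples}
The first two examples use known solvable cases of the HCIZ integral, see the list in \cite{MM}.

\subsection{Uniformly distributed vorticity}
Let $\mu$ be uniform on $[-1,1]$, and let the eigenvalues of $D_N$ have spacing $2/N$. The HCIZ determinant is then of Vandermonde type, and
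\[
\Lambda(\varphi)=\frac12\iint\log\frac{\sinh(\varphi(x)-\varphi(y))}{\varphi(x)-\varphi(y)}\,\dd x\,\dd y .
\]
The mean-field equation \eqref{eq:meanfield} becomes
\[
-\Delta\psi(x)=\int\Bigl(\coth(\varphi(x)-\varphi(y))-\frac1{\varphi(x)-\varphi(y)}\Bigr)\dd y,\qquad\varphi=\beta\psi+\gamma\cdot x .
\]
Condition (B) holds, so Theorem~\ref{th:notMRS} applies.

\subsection{Rossby--Haurwitz waves}
Let $\bar\omega$ be a combination of harmonics of degrees one and two. Let $\mu$ be the free convolution of its law with the semicircle law of variance $\sigma>0$. We show that $\bar\omega$ is a Zeitlin equilibrium.

Let $Y$ be a Gaussian Hermitian matrix with $\E e^{N\Tr AY}=e^{\sigma N^2\tau(A^2)/2}$. The spectral measure of $Y+T_N\bar\omega$ converges to $\mu$, see \cite{AGZ}. Choose conjugation-invariant sets $\mathcal S_N$ of uniformly bounded matrices, with spectral measures uniformly tending to $\mu$, such that $\PP(Y+T_N\bar\omega\in\mathcal S_N)\to1$. For $\varphi\in\cP$, computing $\E[\mathbf 1_{\mathcal S_N}(Y)e^{N\Tr(YT_N\varphi)}]$ by (GZ) and by a Gaussian shift gives
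\[
\PP(Y\in\mathcal S_N)\,e^{N^2(\Lambda(\varphi)+o(1))}=e^{\sigma N^2\|\varphi\|_2^2/2}\,\PP(Y+\sigma T_N\varphi\in\mathcal S_N).
\]
So $\Lambda(\varphi)-\sigma\|\varphi\|_2^2/2$ attains its maximum $C$ at $\varphi=\bar\omega/\sigma$, where $\nabla\Lambda=\bar\omega$. It follows that $I(\omega)\ge\|\omega\|_2^2/(2\sigma)-C$, with equality at $\bar\omega$. Since $\bar\omega$ minimizes $\|\omega\|_2$ on its level set of $\Phi$, it also minimizes $I$ there.

Here $F_\nu$ is linear on the range of $\varphi$, which is impossible for the bounded analytic function $Z'/Z$. By Lemma~\ref{lem:proportional}, $\bar\omega$ is not an MRS equilibrium unless it is monotone zonal.

\subsection{Weak flows}
The following calculation is formal and only indicates the size of the discrepancy. Let $M_k=\int t^k\,\dd\mu$. If $\nu$ is replaced by $\delta_0$, then \eqref{eq:casimirs} determines the Taylor series of $F$, which is the $R$-transform of $\mu$. The MRS equations give the derivative of the cumulant generating function instead:
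\begin{align*}
F(s)&=M_2s+M_3s^2+(M_4-2M_2^2)s^3+\cdots,\\
(Z'/Z)(s)&=M_2s+\tfrac12M_3s^2+\tfrac16(M_4-3M_2^2)s^3+\cdots .
\end{align*}
The two theories agree at the level of the enstrophy. The third Casimir enters Zeitlin's model with twice the MRS coefficient.

\section{Conclusion and outlook}\label{sec:conclusion}
The Euler--Zeitlin system has a thermodynamic limit in which all Casimirs are retained, and its equilibria are steady or rigidly rotating Euler flows. Its entropy comes from free probability. For patch data and generic smooth data, its equilibria differ from those of MRS theory, apart from a possible monotone zonal exception. The conservation laws alone therefore do not determine the equilibrium statistics of a discretization.

Several questions remain open. We have not excluded coincidences among monotone zonal flows, and some do occur, since at minimal energy the constraints force $\omega$ to be linear. We make no claim about ergodicity of \eqref{eq:zeitlin}, nor about which theory is closer to the long-time behavior of the Euler equations. States that stay away from relative equilibria, as the unsteady condensates of \cite{MV20} appear to do, fill an exponentially small part of the shell by Theorem~\ref{th:micro}. Whether they are metastable or permanent is unknown. The integrator of \cite{EJLL} and the algorithm of \cite{MM} for the HCIZ limit offer a way to examine this numerically.

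\appendix
\section{A multiplier rule}\label{app:multiplier}
The entropies used above are not smooth, so we include a proof of the Fritz John rule in the form needed in Section~\ref{sec:equilibria}.

\begin{lemma}\label{lem:multiplier}
Let $\cJ\colon L^2_0\to[0,\infty]$ be convex, and let $\omega$ minimize $\cJ$ on $\{\Phi=\xi\}$, with $\cJ(\omega)<\infty$. Then there is $(\alpha,\beta,\gamma)\neq0$ with $\alpha\ge0$ such that $\varphi=\beta\psi+\gamma\cdot x$ satisfies
\[
\alpha\bigl(\cJ(\omega')-\cJ(\omega)\bigr)\ge\langle\varphi,\omega'-\omega\rangle\qquad\text{whenever }\cJ(\omega')<\infty .
\]
\end{lemma}
\begin{proof}
The set
\[
\bigl\{(\Phi'(\omega)(\omega'-\omega),\,r):\ \cJ(\omega')-\cJ(\omega)\le r\bigr\}\subset\R^4\times\R
\]
is convex and contains the origin. If the origin is not an interior point, then a supporting hyperplane gives the claim. Otherwise there are $\eta>0$ and $\omega_j^\pm$, $j=1,\dots,4$, with $\Phi'(\omega)(\omega_j^\pm-\omega)=\pm\eta\mathbf e_j$ and $\cJ(\omega_j^\pm)\le\cJ(\omega)-\eta$. For $y\in[-1,1]^4$ put
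\[
v(y)=\frac18\sum_{j=1}^4\bigl((1+y_j)\omega_j^++(1-y_j)\omega_j^-\bigr)-\omega .
\]
Then
\[
\Phi(\omega+\varepsilon v(y))-\xi=\frac{\varepsilon\eta}4\,y+\varepsilon^2\bigl(H(v(y)),0\bigr).
\]
For small $\varepsilon>0$, Brouwer's theorem gives a $y$ at which the right side vanishes. By convexity, $\cJ(\omega+\varepsilon v(y))\le\cJ(\omega)-\varepsilon\eta$, which contradicts minimality.
\end{proof}

\end{document}
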